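\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\title[Semi-classical measures on polygons]{Semi-classical measures on polygons: absolute continuity and scarring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a flat torus, weak-$*$ limits of the densities of Schr\"odinger waves are absolutely continuous. We ask whether this survives diffraction by corners. It does on every square-tiled surface and on every polygon made of cells of a rectangular grid, also with source terms or bounded perturbations. It does not on general polygons. Stack two $1\times w$ rectangles with a horizontal offset $b$. For every irrational $b\in(0,1)$ and almost every $w$, the resulting polygon has a sequence of Neumann eigenfunctions whose entire mass concentrates on a segment.
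\end{abstract}

\maketitle

\section{Introduction}

Where can high frequency waves concentrate in a flat billiard? Let $M$ be a flat torus, a compact flat surface with cone points, or a polygon with Dirichlet or Neumann conditions. To a bounded sequence $(u_{0,n})$ in $L^2(M)$ we attach
$$u_n=e^{it\Delta}u_{0,n},\qquad \nu_n=|u_n|^2\,dt\,dx .$$
When the $u_{0,n}$ are normalized eigenfunctions, the weak-$*$ limits of $|u_{0,n}|^2dx$ are called quantum limits. Our starting point is a theorem of Bourgain~\cite{Bo} and Anantharaman--Maci\`a~\cite{AM} (see also~\cite{Ja}).

\begin{thm}\label{t1}
If $M=\R^d/\Z^d$, all weak-$*$ limits of $(\nu_n)$ are absolutely continuous.
\end{thm}

\begin{rem}
Burq~\cite{Bu} showed that this property passes automatically to inhomogeneous equations, and hence to bounded perturbations of $\Delta$. Absolute continuity also holds in the interior of the disk~\cite{ALM}. These geometries are all completely integrable.
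\end{rem}

Much less is known for polygons with diffracting corners. In a rational polygon, a density one subsequence of eigenfunctions equidistributes~\cite{MR}. In any polygon, eigenfunctions keep a fixed proportion of their mass in each neighbourhood of the set of vertices~\cite{HHM}; see also~\cite{BZ}. Bogomolny and Schmit~\cite{BS} predicted ``superscars'', which fill a strip of periodic orbits. None of this decides whether a quantum limit can be singular, for instance by charging an orbit which joins two vertices. We show that the answer depends on the arithmetic of the polygon.

Call \emph{grid polygon} the interior, assumed connected, of a finite union of closed cells of a rectangular grid. The L-shaped membrane is an example.

\begin{thm}\label{t2}
On a grid polygon $P$, with Dirichlet or Neumann conditions, all weak-$*$ limits of $(\nu_n)$ on $\R\times\overline P$ are absolutely continuous. In particular, so are all quantum limits.
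\end{thm}

For $0<b<1$ and $w>0$, let $P_{b,w}$ be the interior of
$$[0,1]\times[0,w]\ \cup\ [b,1+b]\times[-w,0].$$
This right-angled octagon is a grid polygon when $b$ is rational.

\begin{thm}\label{t3}
Let $b$ be irrational. For all $w$ in a set of full measure, which is also residual, $P_{b,w}$ has normalized Neumann eigenfunctions $u_k$ such that
$$|u_k|^2\,dx\,dy\ \rightharpoonup\ \tfrac12\bigl(1_{[0,1]}+1_{[b,1+b]}\bigr)(x)\,dx\otimes\delta_{y=0}.$$
\end{thm}

Thus Theorem~\ref{t1} holds on $P_{b,w}$ for every $w$ if $b$ is rational, and fails for almost every $w$ otherwise. To our knowledge, Theorem~\ref{t3} is the first example of a singular quantum limit on a polygon. Our proof exhibits no explicit height $w$, and we do not know a Dirichlet analogue.

Both theorems concern the same waves, $\cos(\pi Nx)e^{-\beta|y|}$ with $1\ll\beta\ll N$. Such a wave on the upper rectangle matches the corresponding wave on the lower one only up to a phase $\pi Nb$. For rational $b$ the mismatch is zero or of order one, and in both cases the wave cannot exist. For irrational $b$ the mismatch can be of order $N^{-1/4}$. It then couples the wave weakly to the transverse oscillations of the rectangles, and for suitable $w$ this coupling binds the wave to the line $y=0$.

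The mechanism resembles a Feshbach resonance. Varying a length to pass from approximate to true eigenfunctions is an idea of Hassell~\cite{Ha}; we implement it by spectral averaging, as in~\cite{SW,We}. The proof of Theorem~\ref{t2} separates rational from irrational directions as in~\cite{AM}, and expands in Fourier series on cylinders as in~\cite{BZ}. Its new ingredient is Proposition~\ref{line}.

\section{Inhomogeneous Schr\"odinger equations on tiled surfaces}

\begin{defn}
A \emph{tiled surface} is a compact translation surface $X$ with a finite covering $\pi:X\to\R^2/L$, for some lattice $L$, which is branched only over $0$ and is a translation in local charts. Its Laplacian has form domain $H^1(X)$. Following~\cite{Bu}, a sequence $(u_n)$ bounded in $L^2((0,T)\times X)$ has property $(AC_T)$ if all weak-$*$ limits of $|u_n|^2dt\,dx$ are absolutely continuous.
\end{defn}

\begin{thm}\label{t4}
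Let $X$ be a tiled surface and $T>0$. Let $(u_{0,n})$ and $(f_n)$ be bounded in $L^2(X)$ and $L^1((0,T);L^2(X))$. Then the solutions of
$$(i\partial_t+\Delta)u_n=f_n,\qquad u_n|_{t=0}=u_{0,n}$$
have property $(AC_T)$.
\end{thm}

Four reflected copies of a grid polygon glue into a tiled surface. Neumann solutions extend evenly to it and Dirichlet solutions extend oddly. So Theorem~\ref{t4} holds on grid polygons, and contains Theorem~\ref{t2}.

\begin{cor}
On a tiled surface or a grid polygon, let $V\in L^1_{\rm loc}(\R;\mathcal L(L^2))$. Solutions of $(i\partial_t+\Delta+V(t))u_n=0$ with data bounded in $L^2$ have property $(AC_T)$ for all $T$.
\end{cor}

As in~\cite{Bu}, Gronwall's inequality shows that $f_n=-Vu_n$ satisfies the assumption of Theorem~\ref{t4}.

The main point is to exclude concentration on the closed lines through the cone points.

\begin{prop}\label{line}
Let $w>0$, let $A_\pm$ be unitary $r\times r$ matrices, and put $S=(0,1)\times(-w,w)$. Let $\mathcal V$ be the space of $v\in H^1(S;\C^r)$ with $v(1,y)=A_\pm v(0,y)$ for $\pm y>0$. For each $\eps>0$ there is $\delta>0$ with the following property. If $E\in\R$, $u\in\mathcal V$, $f\in L^2(S)$ and
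$$\int_S(\nabla u\cdot\nabla\bar v-Eu\cdot\bar v+f\cdot\bar v)=0$$
for all $v\in\mathcal V$ vanishing near $y=\pm w$, then $\int_{|y|<\delta}|u|^2\le\eps(\|u\|^2+\|f\|^2)$.
\end{prop}

\begin{proof}
Normalize $\|u\|^2+\|f\|^2=1$. If $E\le1$, then $u$ is bounded in $H^1$ near $y=0$, which suffices. So let $E=\lambda^2$ with $\lambda>1$.

Let $V_0$ be spanned by the vectors which are eigenvectors of $A_+$ and $A_-$ for the same eigenvalue. Both $V_0$ and $V_0^\perp$ are invariant, so we treat them separately. On $V_0$, the Fourier coefficients in $x$ solve $u_k''+(\lambda^2-k^2)u_k=f_k$ on all of $(-w,w)$. Hence $|u_k(y)|\lesssim\|u_k\|+\|f_k\|$ for $|y|\le w/2$, which suffices. From now on $V_0=0$.

\emph{Step 1: Fourier modes.}
On each half $\pm y>0$, expand $u$ in an orthonormal eigenbasis of $-i\partial_x$ with boundary condition $A_\pm$. We index it by the eigenvalue $k$, with multiplicity, and sums over $k$ include both halves. As a function of $|y|\in(0,w)$, $u_k$ solves the equation above. Put
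$$h_k=u_k(0),\qquad g_k=u_k'(0),\qquad d_k=\|u_k\|+\|f_k\|,\qquad \beta_k=|k^2-\lambda^2|^{1/2},$$
so that $\sum d_k^2\lesssim1$. Call $k$ \emph{evanescent} if $k^2>\lambda^2+1$, and \emph{propagating} otherwise. Variation of constants gives, in the propagating and evanescent cases respectively,
\begin{gather}
\sup|u_k|+(1+\beta_k)^{-1}|g_k|\lesssim d_k,\label{pr}\\
|g_k+\beta_kh_k|+\sup_{[0,w/2]}|u_k-h_ke^{-\beta_ky}|+\beta_k^{-1/2}|h_k|\lesssim d_k.\label{ev}
\end{gather}
Integrating by parts in the weak formulation yields
\begin{equation}\label{flux}
\sum_kg_k\overline{v_k(0)}=0\qquad(v\in\mathcal V).
\end{equation}
Taking $v=u$ and using \eqref{pr} and \eqref{ev}, we get
\begin{equation}\label{en}
\sum_{k\text{ evanescent}}\beta_k|h_k|^2\lesssim\lambda .
\end{equation}
If $|k|\ge\lambda+J$ with $J\ge1$, then $\beta_k^2\ge\lambda J$. Consequently
$$\int_{|y|<\delta}|u|^2\lesssim\delta+\frac1J+\delta\sum_{\lambda<|k|<\lambda+J}|h_k|^2 .$$
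It remains to bound the last sum by a constant depending only on $J$. By symmetry, consider $k>0$. Put $H=e^{-i\lambda x}u(x,0)$ and $\xi=k-\lambda$. For $|s|<1/2$ we have $\|H\|_{H^s(0,1)}^2\approx\sum\langle\xi\rangle^{2s}|h_k|^2$, uniformly in $\lambda$. So it is enough to prove $\|H\|_{H^{-1/4}}\lesssim1$.

\emph{Step 2: an estimate with compact remainder.}
Let $H_\pm$ be the extensions of $H$ to $\R$ with $H_\pm(x+1)=e^{-i\lambda}A_\pm H_\pm(x)$. Put $V=H_++H_-$, which equals $2H$ on $(0,1)$. Let $\mathsf L(\xi)$ be either $e^{-i\pi/4}(1+i\xi)^{1/2}$ or $e^{i\pi/4}(1-i\xi)^{1/2}$. We claim that
\begin{equation}\label{abel}
\|\mathsf L(D)V\|_{H^{-3/4}(0,1)}\lesssim1+\|H\|_{H^{-1/3}}.
\end{equation}
Test against $\psi\in C_c^\infty(0,1)$, and add \eqref{flux} with $v=(2\lambda)^{-1/2}e^{i\lambda x}\psi$. This reduces the claim to bounding the sum of
$$\langle\xi\rangle^{-3/2}\bigl|\mathsf L(\xi)h_k+(2\lambda)^{-1/2}g_k\bigr|^2 .$$
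There are three cases.
\begin{itemize}
\item For propagating $k$ we have $\beta_k^2\le1+2\lambda|\xi|$, so this term is $O(d_k^2)$.
\item For evanescent $k>0$ we have $|\mathsf L(\xi)-\beta_k/\sqrt{2\lambda}|\lesssim\langle\xi\rangle^{-1/2}+\xi/\sqrt\lambda$. The term is therefore $O(d_k^2+\langle\xi\rangle^{-5/2}|h_k|^2+\lambda^{-1}\beta_k|h_k|^2)$.
\item For evanescent $k<0$ we have $|\xi|\ge\max(\lambda,\beta_k)$. The term is $O(d_k^2+(\lambda^{-1/2}+\lambda^{-1}\beta_k)|h_k|^2)$, and $\lambda^{-1/2}\le\lambda^{-1}\beta_k+\beta_k^{-1}$.
\end{itemize}
Now \eqref{ev} and \eqref{en} give \eqref{abel}.

For the first choice of $\mathsf L$, the operator $\mathsf L(D)^{-1}$ is convolution with a multiple of $x_+^{-1/2}e^{-x}$. Write $\mathsf L(D)V=F_0+F_1+F_2$, where $\|F_0\|_{H^{-3/4}(\R)}$ is bounded as in \eqref{abel}, $F_1$ is supported in $x\le0$, and $F_2$ in $x\ge1$. On $(1/3,1)$, $\mathsf L(D)^{-1}F_2$ vanishes. On the same interval $\mathsf L(D)^{-1}F_1$ is smooth, with derivatives $O(1+\|H\|_{H^{-1/3}})$. This bounds $H$ in $H^{-1/4}(1/3,1)$. The second choice of $\mathsf L$ does the same on $(0,2/3)$. Hence
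\begin{equation}\label{cpt}
\|H\|_{H^{-1/4}}\lesssim1+\|H\|_{H^{-1/3}}.
\end{equation}

\emph{Step 3: removing the remainder.}
Suppose that $\|H\|_{H^{-1/4}}\to\infty$ along a sequence. Then $\lambda\to\infty$ by \eqref{pr} and \eqref{en}. Along a subsequence, $e^{i\lambda}$ converges and $H/\|H\|_{H^{-1/4}}$ converges strongly in $H^{-1/3}$. The limit is nonzero by \eqref{cpt}. By \eqref{pr}, its two extensions have Fourier spectrum in $[0,\infty)$.

Their difference is thus the boundary value of a holomorphic function in the upper half-plane. It vanishes on $(0,1)$, hence everywhere. So the two extensions have the same Fourier coefficients. These lie in $V_0=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t4}]
We first reduce to $f_n=0$; this step is Burq's theorem~\cite{Bu}. Cut $(0,T)$ into $O(1/\eps)$ intervals on which $\int\|f_n\|\,dt\le\eps$. On each of them $u_n$ is within $\eps$ of a free solution in $L^\infty_tL^2_x$. If the theorem holds for free solutions, the singular part of any limit has mass at most $2T\eps^2$, hence vanishes.

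So let $f_n=0$. Subtracting a weak limit, we may assume $u_{0,n}\rightharpoonup0$. Let $\nu$ be a limit of $(\nu_n)$. It suffices to show that $\pi_*\nu$ is absolutely continuous.

Fix a rational direction. After a rotation and a dilation it is horizontal, $L\cap\{y=0\}=\Z\times\{0\}$, and $L$ lies on the lines $y\in2w\Z$. The lifts of $S$ to $X$ turn $u_n$ into a $\C^r$-valued function as in Proposition~\ref{line}, with permutation matrices $A_\pm$. Apply that proposition to the time Fourier transform of $\chi(t)u_n$, $\chi\in C_c^\infty(\R)$, and use Plancherel's theorem. We find that
\begin{equation}\label{nomass}
\pi_*\nu\ \text{ gives no mass to }\R\times\{y=0\}.
\end{equation}

Next we show that the $(t,y)$ marginal $\bar\nu$ of $\pi_*\nu$ is absolutely continuous on $0<y<2w$. There $v_n=e^{-it\partial_x^2}u_n$ solves $(i\partial_t+\partial_y^2)v_n=0$, with values in $L^2((0,1);\C^r)$. Take $\psi\in C_c^\infty(0,2w)$ equal to $1$ on an open interval $U$. Take a smooth real function $q$ which vanishes near $0$ and equals $1$ near $\pm\infty$. After a diagonal extraction, let $\nu^R$ be the limit of $\|q(D_y/R)\psi v_n\|^2dt\,dy$, for $R\in\mathbb N$.

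For $a\in C_c^\infty(\R\times U)$, put $A=a(t,y)D_y^{-1}q(D_y/R)^2$. The identity $\int\frac d{dt}\langle A\psi v_n,\psi v_n\rangle dt=0$ gives $\int\partial_ya\,d\nu^R=O_a(1/R)$. The terms containing $[\partial_y^2,\psi]$ are negligible because $\psi'$ and $a$ have disjoint supports. So a limit $\nu^\infty$ of the $\nu^R$ is independent of $y$ on $\R\times U$. Its $t$ marginal has bounded density, so it is absolutely continuous there.

On the other hand, $(1-q(D_y/R))\psi v_n$ is bounded pointwise by $C\sqrt R$. For a compact null set $K\subset\R\times U$ we therefore have $\bar\nu(K)\le2\nu^R(K)$ for all $R$. Hence $\bar\nu(K)\le2\nu^\infty(K)=0$, as claimed.

Finally, let $\mu$ be a microlocal defect measure~\cite{Ge} of $(u_n)$ in the space variables, with $t$ as a parameter. It lives on $\R\times(X\setminus\pi^{-1}(0))\times S^1$ and projects to $\nu$, by \eqref{nomass}. The same commutator identity, with operators of order $-1$ in flat charts, gives $\omega\cdot\nabla_x\mu=0$ for $\omega\in S^1$. Push $\mu$ forward to the torus and disintegrate it in $(t,\omega)$.

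If $\omega$ is irrational, the conditional measure is a multiple of length on each of the two half-orbits issuing from $0$. It is finite, so it vanishes on them. It is then invariant under the whole flow, and is Lebesgue measure. The irrational directions thus contribute a bounded density.

Each of the countably many rational directions contributes a measure which, by \eqref{nomass}, is carried by $0<y<2w$. This measure is independent of $x$, and its $(t,y)$ marginal is at most $\bar\nu$. So it too is absolutely continuous.
\end{proof}

\section{Scarred eigenfunctions}

Fix an irrational $b\in(0,1)$ and put
$$c=\tfrac{1+b}2,\qquad\ell=1-c<\tfrac12,\qquad s_n=\sin(\pi nc).$$
The two rectangles meet along $I=(c-\ell,c+\ell)$. Let $\cP^\sigma$ be the space of entire functions $\Phi(\xi)=\langle\gamma,e^{i\pi\xi s}\rangle$, where $\gamma\in H^\sigma(\R)$ is supported in $[-\ell,\ell]$. Its squared norm is equivalent to $\sum_{n\in\Z}\langle n\rangle^{2\sigma}|\Phi(n)|^2$, and the $\gamma\in C_c^\infty(-\ell,\ell)$ are dense.

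Up to a constant, the numbers $s_n\Phi(n)$ are the Fourier coefficients of $\gamma(\cdot-c)-\gamma(\cdot+c)$ on $\R/2\Z$. Write $\gamma=\chi_1\gamma+\chi_2\gamma$, with $\chi_1\in C_c^\infty(-c,\ell)$ and $\chi_2\in C_c^\infty(-\ell,c)$. Each piece is recovered from that difference by a smooth cutoff and a translation. Hence $|\Phi(n)|\le C_M\sum_i\langle n-i\rangle^{-M}|s_i\Phi(i)|$ for all $M$, and
\begin{equation}\label{samp}
\sum_n\omega(n)|\Phi(n)|^2\lesssim\sum_n\omega(n)s_n^2|\Phi(n)|^2
\quad\text{if }\ \omega(n)\lesssim\langle n-i\rangle\,\omega(i).
\end{equation}
So a form $\sum s_n^2\rho_n\Phi(n)\overline{\Psi(n)}$ with $|\rho_n|\approx\omega(n)$ and $0\le\arg\rho_n\le\pi-\vartheta$, $\vartheta>0$, is coercive after a rotation. It is then invertible by the Lax--Milgram lemma.

We shall be led to the following model. Let $\cS=\{1,4,9,\dots\}$, $\tau>0$ and $\Im\phi\ge0$. For $j\ge1$ put $\theta_j=\phi\sqrt j$ if $j\in\cS$, and $\theta_j=0$ otherwise. Define
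$$r_j=|j|^{-1/2}\quad(j<0),\qquad r_j=-j^{-1/2}\cot(\theta_j+i\tau\sqrt j)\quad(j>0).$$
There is a unique $\Phi\in\cP^{-1/4}$ such that
\begin{equation}\label{model}
\sum_{j\ne0}s_j^2r_j\Phi(j)\overline{\Psi(j)}=\overline{\Psi(0)}\qquad(\Psi\in\cP^{-1/4}).
\end{equation}
Put $m_\infty=\Phi(0)$. Taking $\Psi=\Phi$ shows that $m_\infty\neq0$ and $\Im m_\infty\le0$.

\begin{prop}\label{design}
For every $\delta>0$ there are $\tau>0$ and a real $\phi$ such that $0\le\arg(-m_\infty)\le\delta$.
\end{prop}

We prove this in Section~\ref{sec4}. Below, a \emph{Herglotz function} is a holomorphic function on the upper half-plane with nonnegative imaginary part.

\begin{proof}[Proof of Theorem~\ref{t3}]
\emph{Step 1: reduction to a quadratic form.}
Let $\mathcal O$ be the odd part of $\cP^{-1/2}$. For $n\ge1$ put
$$\beta_n^2=\pi^2n^2-z,\qquad\rho_n(z,w)=\frac{\coth(\beta_nw)}{\beta_n}.$$
For $w>0$, $\rho_n$ is a Herglotz function of $z$. Its poles $E'$ have principal part $\varrho/(E'-z)$ with $\varrho\ge1/w$.

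Let $z=E$ be real and not a pole, and let $\Phi\in\mathcal O$. On $R_+=(0,1)\times(0,w)$ define
\begin{equation}\label{u}
u=2\sum_{n\ge1}s_n\Phi(n)\frac{\cosh\beta_n(w-y)}{\beta_n\sinh\beta_nw}\cos(\pi nx).
\end{equation}
The $n$-th term has squared $L^2$ norm $2s_n^2\rho_n'(E)|\Phi(n)|^2$. The function $u\in H^1(R_+)$ solves $(\Delta+E)u=0$. Its normal derivative vanishes except on $I\times\{0\}$, where it is $g(c+s)=-i\gamma(s)$, which is odd about $c$. Suppose that
\begin{equation}\label{ker}
\sum_{n\ge1}s_n^2\rho_n\Phi(n)\overline{\Psi(n)}=0\qquad(\Psi\in\mathcal O).
\end{equation}
Then the trace of $u$ on $I$ is even about $c$. Setting $u(2c-x,-y)=u(x,y)$ thus extends $u$ to an element of $H^1(P_{b,w})$. Since $g$ is odd, the two fluxes through $I$ cancel, and $u$ is a Neumann eigenfunction.

\emph{Step 2: parameters.}
Fix $[w_1,w_2]\subset(0,\infty)$. Constants $C$ depend only on this interval and on $b$. A small $\eps_0\in(0,1]$, with the same dependence, is chosen in Step 5. Let $\beta$ be large, put $\delta=\beta^{-6}$, and take $\tau,\phi,m_\infty$ from Proposition~\ref{design}. For an integer $N$ put
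$$\Lambda=\pi\sqrt{2N},\qquad m_*=\Lambda|m_\infty|,\qquad E_*=\pi^2N^2-\beta^2,\qquad z_*=E_*+i\eps_0 .$$
We let $N\to\infty$ along a sequence such that
\begin{equation}\label{tune}
s_N^2m_*\to\beta .
\end{equation}
Such a sequence exists because $c$ is irrational. Indeed, take large $q$ with $\alpha=\operatorname{dist}(qc,\Z)<1/q$. Let $N=kq$, where $k$ is the first integer with $(\pi k\alpha)^2\pi\sqrt{2kq}\,|m_\infty|\ge\beta$. Then $k\to\infty$ and $k\alpha\to0$, which gives \eqref{tune}. In particular $s_N\to0$ and $s_{N-j}^2\to s_j^2$ for each $j$.

Let $Q(z,w)$ be the form in \eqref{ker} \emph{without the term $n=N$}. We use \eqref{samp} with $\omega_N(n)=(1+|n^2-N^2|/N)^{-1/2}$. Since $s_N\to0$, it remains true when $n=\pm N$ are omitted on the right. When $Q$ is invertible, define $\Phi^{(n)}\in\mathcal O$ by $Q(\Phi^{(n)},\Psi)=\overline{\Psi(n)}$, and put
$$m(z,w)=\Phi^{(N)}(N).$$
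For real $w$, the function $-m$ is Herglotz in $z$.

We also need $z=z_*$ and complex $w$, with $w_1/2\le\Re w\le2w_2$ and $0\le\Im w\le1$. For $n>N$ we have $\rho_n=\beta_n^{-1}(1+O(e^{-|\beta_n|/C}))$ and $\arg\beta_n^{-1}\approx\eps_0|\beta_n|^{-2}$. For $n<N$ we write
$$\rho_n=-\frac{\cot(\eta_nw)}{\eta_n},\qquad\eta_n=(z-\pi^2n^2)^{1/2}.$$
The argument of $-\cot(\eta_nw)$ is at distance $\gtrsim\min(1,\Im(\eta_nw))\gtrsim\eps_0/|\eta_n|$ from $0$ and $\pi$, whereas $\arg\eta_n\lesssim\eps_0/|\eta_n|^2$. So for large $N$ all these $\rho_n$ have positive imaginary part. Hence $Q$ is invertible and holomorphic in $w$ on this region.

\emph{Step 3: convergence to the model.}
Let $w'\in[w_1,w_2]$ and $w^*=w'+i\tau/\Lambda$. For $n<N$ we have $\Im(\eta_nw^*)\ge\frac12\tau\sqrt{N-n}$. So, at $(z_*,w^*)$,
\begin{equation}\label{abs}
|\rho_n|\approx\Im\rho_n\approx|\eta_n|^{-1}\qquad(n<N).
\end{equation}
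The constants here are absolute if $N-n\ge\tau^{-2}$, and depend on $\tau$ otherwise. Thus $\Lambda Q$ is coercive for the weight $\omega_N$, after a rotation, uniformly in $N$.

Suppose that $w'=w'_N$ satisfies $\Lambda w'\sqrt j\to\theta_j$ modulo $\pi$ for every $j\ge1$. Then $\Lambda\rho_{N-j}\to r_j$ for every $j\ne0$. The functions $\Lambda^{-1}\Phi^{(N)}(N-\cdot)$ are bounded in $\cP^{-1/2}$, and their weak limits lie in $\cP^{-1/4}$ by Fatou's lemma. Test the equation against $\Psi(N-n)-\Psi(N+n)$, where $\Psi$ comes from a smooth $\gamma$. We see that each weak limit solves \eqref{model}. Therefore $m(z_*,w^*)/\Lambda\to m_\infty$.

It follows that there are $J_0$ and $\delta'>0$ such that, for large $N$,
\begin{equation}\label{near}
|F(w^*)-1|\le2\delta,\qquad\text{where }F(w)=-m(z_*,w)/m_*,
\end{equation}
whenever $\operatorname{dist}(\Lambda w'\sqrt j-\theta_j,\pi\Z)\le\delta'$ for all $j\le J_0$. Call such a point $w'$ a \emph{centre}.

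The square roots of the squarefree integers are linearly independent over $\mathbb Q$, and $\theta_{jk^2}=k\theta_j$. By Kronecker's theorem, there is $L_0$ independent of $N$ such that every subinterval of $[w_1,w_2]$ of length $L_0/\Lambda$ contains a centre.

\emph{Step 4: averaging in $w$.}
For $n<N$ put $A_n=-s_n^2\Phi^{(n)}(n)$ and $B_n=\rho_n+\rho_n^2A_n$. Testing the equation for $\Phi^{(n)}$ against itself gives $-1/A_n=\rho_n+\sigma_n$ with $\Im\sigma_n\ge0$. Thus $B_n=\rho_n\sigma_n/(\rho_n+\sigma_n)$, and
$$\Im A_n\ge0,\qquad\Im B_n\ge0,\qquad|A_n|\le1/\Im\rho_n .$$
Consequently
$$Z(w)=\sum_{1\le n<N}\Im\bigl(\rho_n+B_n+|\eta_n|^{-2}A_n\bigr)(z_*,w)$$
is harmonic and nonnegative. By \eqref{abs}, for large $N$,
$$Z(w^*)\le C\sum_{n<N}|\eta_n|^{-1}+C_\tau N^{-1/2}\le C_1 ,$$
where $C_1$ depends on neither $\tau$ nor $\eps_0$.

Let $w'$ be a centre. Consider the upper half-disc of radius $100\tau/\Lambda$ about $w'$, with harmonic measure seen from $w^*$. The diameter has measure at least $0.9$, and on it the density is at most $\Lambda/(\pi\tau)$.

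Since $\Im F\ge0$, the function $G=i/(F-1+i)$ satisfies $|G|\le1$, and so $|1-G|^2\le2\Re(1-G)$. By \eqref{near}, the mean of $\Re(1-G)$ is $O(\delta)$. Apply Markov's inequality to this function and to $Z$. For a suitable $C$, the open set
$$\Omega_N=\{w\in(w_1/2,2w_2):\ |F(w)-1|<C\sqrt\delta,\ Z(w)<10C_1\}$$
has harmonic measure at least $1/2$. It therefore meets the diameter in a set of length at least $\tau/\Lambda$.

Hence there is $c_\beta>0$ such that $|\Omega_N\cap U|\ge c_\beta|U|$ for every interval $U\subset[w_1,w_2]$ and all $N$ large in terms of $U$. By Lebesgue's density theorem, the $G_\delta$ set $\limsup_N\Omega_N$ has full measure in $[w_1,w_2]$.

\emph{Step 5: a spectral gap.}
Let $w\in\Omega_N$. We claim that $Q(E',w)$ is defined and invertible whenever $|E'-E_*|\le\eps_0$. We use that a Herglotz function with principal part $\varrho/(E'-z)$ at $E'$ has imaginary part at least $\varrho/(2\eps_0)$ at $z_*$. If some $\rho_n$ had a pole at $E'$, this would give $Z(w)\ge1/(C\eps_0)$.

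Otherwise $Q$ is a holomorphic self-adjoint Fredholm family near $E'$, with positive derivative. Suppose it has a kernel at $E'$, and take $\Phi$ in the kernel with $\sum_{n\ne N}s_n^2\rho_n'|\Phi(n)|^2=1$. The residue of $Q^{-1}$ is the inverse of $\partial_zQ$ restricted to the kernel. So $A_n$ has a pole with $\varrho\ge s_n^2|\Phi(n)|^2$, and $B_n$ has one with $\varrho\ge\rho_n^2s_n^2|\Phi(n)|^2$. Therefore
$$Z(w)\ge\frac{\Xi}{C\eps_0},\qquad\Xi=\sum_{n<N}(\eta_n^{-2}+\rho_n^2)s_n^2|\Phi(n)|^2 .$$
For $n<N$ we have $\rho_n'\le w(\eta_n^{-2}+\rho_n^2)$ and $|\rho_n|\le CN(\eta_n^{-2}+\rho_n^2)$. For $n>N$ we have $\rho_n'\le C\rho_n/N$. Moreover $Q(\Phi,\Phi)=0$ gives
$$\sum_{n>N}s_n^2\rho_n|\Phi(n)|^2\le\sum_{n<N}s_n^2|\rho_n||\Phi(n)|^2\le CN\Xi .$$
The normalization of $\Phi$ now implies $1\le C\Xi$, and again $Z(w)\ge1/(C\eps_0)$. We fix $\eps_0$ so small that this contradicts $Z(w)<10C_1$. The claim follows.

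\emph{Step 6: the eigenfunction.}
By Step 5, the measure representing the Herglotz function $-m(\cdot,w)$ vanishes on $[E_*-\eps_0,E_*+\eps_0]$. So for $|E-E_*|\le\eps_0/2$,
$$|m(E)-m(z_*)|+\eps_0|m'(E)|\le C|\Im m(z_*)|\le C\beta^{-3}m_* .$$
With \eqref{tune} this gives, for large $N$,
$$-s_N^2\rho_N(E)m(E)=\frac\beta{\sqrt{\beta^2-(E-E_*)}}\bigl(1+O(\beta^{-3})\bigr).$$
At $E=E_*\pm\eps_0/2$ the right side is $1\pm\eps_0/(4\beta^2)+O(\beta^{-3})$. For large $\beta$, the real function on the left therefore equals $1$ at some intermediate $E$.

At this energy $\Phi=\Phi^{(N)}$ satisfies \eqref{ker}, so \eqref{u} is an eigenfunction. We have $\Phi(N)=m$ and $\sum_{n\ne N}s_n^2\rho_n'|\Phi(n)|^2=-m'$. The mass of all the other terms of \eqref{u}, divided by that of the $N$-th term, is thus
$$\frac{|m'|}{s_N^2\rho_N'm^2}=\frac{|m'|}{|m|}\,\frac{\rho_N}{\rho_N'}\le C\beta^{-3}\beta^2=\frac C\beta .$$
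The $N$-th term is a multiple of $\cos(\pi Nx)\cosh\beta_N(w-y)$, with $\beta_N=\beta+O(1)$. Its normalized density on $R_+$ tends to $dx\otimes\delta_{y=0}$ as $N,\beta\to\infty$.

We conclude by intersecting the sets $\limsup_N\Omega_N$ over all large integers $\beta$, and exhausting $(0,\infty)$ by intervals $[w_1,w_2]$.
\end{proof}

\section{The model problem}\label{sec4}

We deduce Proposition~\ref{design} from an extremal problem with positive weights. Put $a_j=s_j^2/j$. Let $D$ be large and $1\le t\le e^{2D}$. On $\cP^{-1/4}$ define
\begin{gather*}
\|\Phi\|_0^2=\sum_{j\ne0}s_j^2|j|^{-1/2}|\Phi(j)|^2,\\
\|\Phi\|_t^2=\|\Phi\|_0^2+e^{2D}\sum_{j\ge1,\,j\notin\cS}a_j|\Phi(j)|^2+t\sum_{j\in\cS}a_j|\Phi(j)|^2,
\end{gather*}
and let $M(t)=\sup_{\Phi\neq0}|\Phi(0)|^2/\|\Phi\|_t^2$.

\begin{lem}\label{stretch}
For every $R\ge2$ there are $D$ and $t\ge1$ with $2R^2t\le e^{2D}$ and $M(R^2t)\le CR^{-2}M(t)$, where $C$ is absolute.
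\end{lem}

\begin{proof}[Proof of Proposition~\ref{design}]
We may assume $\delta<1$. Take $R$ large, $D$ and $t$ from the lemma, and $\tau=e^{-2D}$. If $\phi=iy$ and $t'=1/(y+\tau)$, then the form in \eqref{model} is $Q_1+iQ_2$, with $Q_1,Q_2\ge0$ and $Q_1+Q_2\approx\|\cdot\|_{t'}^2$. Hence $|m_\infty(iy)|\approx M(t')$, with absolute constants.

Suppose that $\arg(-m_\infty)>\delta$ for all real $\phi$. This function is bounded and harmonic in $\phi$, and continuous up to the real axis. So it is at least $\delta$ in the upper half-plane, and $f=(-e^{-i\delta}m_\infty)^{\pi/(\pi-\delta)}$ is a Herglotz function. By the Schwarz--Pick lemma, $|f(iy)|\le(y/y')|f(iy')|$ for $0<y'<y$.

Take $y=1/t-\tau$ and $y'=1/(R^2t)-\tau$, so that $y/y'\le2R^2$. We get
$$M(t)\le CR^{2-2\delta/\pi}M(R^2t)\le CR^{-2\delta/\pi}M(t),$$
which is false for large $R$.
\end{proof}

The idea of Lemma~\ref{stretch} is that the heavy weight $e^{2D}$ makes the evaluations at $0$ and at the small squares almost proportional. The estimates use Carleman's quenching functions $e^{Dh}$, and division by a linear factor as in de Branges spaces.

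\begin{proof}[Proof of Lemma~\ref{stretch}]
\emph{Step 1: set-up.}
Put $\zeta=e^{i\pi s}$, and let $J$ be the arc $|s|\le\ell$, of normalized length $\ell$. Let $0<\eps\le\ell/20$. Choose polynomials $h,\tilde h$ vanishing at $0$ such that, on the unit circle,
$$\Re h\le\ell-1_J+\eps/2,\qquad\Re\tilde h\le1_{J^\circ}-\ell+\eps/2 .$$
They exist because the right sides are lower semicontinuous with positive mean. In each inequality the difference of the two sides has mean $\eps/2$. Therefore, independently of $\eps$,
$$|h'(0)|\ge\ell,\qquad|h(\zeta)|+|\tilde h(\zeta)|\le8|\zeta|\quad(|\zeta|\le1/2).$$
For a Laurent polynomial $p$, let $\|p\|$ be the sum of the moduli of its coefficients. By Cauchy's estimates on $|\zeta|=\vartheta$, we can fix a small $\vartheta>0$, depending only on $\ell$, with the following property. For $n=\lfloor\vartheta D\rfloor$ and $D$ large, the Taylor polynomials $p$ of $e^{-Dh}$ and $e^{-D\tilde h}$ of degree at most $n$ satisfy $\|p\|\le e^{\ell D/10}$.

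Write $e^{Dh}=\sum O_i\zeta^i$, so that $|O_i|\le2^ie^{4D}$. Carath\'eodory's inequality gives $\sum|O_i|r^i\ge e^{\ell rD/2}$. If $r$ is small in terms of $R$ and $\vartheta$, the terms with $i>n/R$ contribute at most $1$. So there is $c_1>0$, independent of $\eps$, such that for large $D$
\begin{equation}\label{big}
|O_{i_0}|\ge e^{c_1D}\qquad\text{for some }i_0\le n/R .
\end{equation}
Now fix $\eps\le c_1/5$. Finally let $D=\sqrt q$, where $q$ is a large continued fraction denominator of $c$. Then $|s_j|\ge1/q$ for $1\le j<q$, so that
\begin{equation}\label{dio}
a_j\ge D^{-6}\qquad(1\le j<D^2).
\end{equation}

Put $\kappa=e^{-(1-\ell)D}$. Let $|\Phi|_t$ be defined like $\|\Phi\|_t$, but omitting the squares $j\le n$ from the last sum. Let $\cP_0$ be the subspace of those $\Phi$ which vanish at all non-squares in $[1,n]$.

\emph{Step 2: upper bounds.}
Let $S(\xi)=\sin(\pi\sqrt\xi)/(\pi\sqrt\xi)$, and $S_j(\xi)=S(\xi)/(\xi-j)$ for $j\in\cS$. Thus $|S_j(j)|=1/(2j)$, $S_j$ vanishes at the other squares, and $S\ge1$ on $(-\infty,0]$. Let $T$ be any of these functions. They are uniformly $O(e^{\pi\sqrt{|\xi|}})$. So by Cauchy's estimates, $T(\zeta\partial_\zeta)F$ is controlled in $C^1$ near $J$ by the supremum of $F$ on any fixed complex neighbourhood of $J$.

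Apply this to $F=p\,e^{Dh}=\sum F_i\zeta^i$, where $p$ has degrees in $[-n,n]$. On a small neighbourhood of $J$ we have $|F|\le\|p\|\kappa e^{\eps D}$. Hence, by \eqref{samp},
$$\Bigl|\sum_iT(i)F_i\Phi(i)\Bigr|=|\langle\gamma,T(\zeta\partial_\zeta)F\rangle|\le C_\eps\|p\|\kappa e^{\eps D}\|\Phi\|_0 .$$
On a circle slightly larger than the unit circle, $|F|\le\|p\|e^{(\ell+\eps)D}$. So $|T(i)F_i|\le C_\eps\|p\|e^{(\ell+\eps)D}e^{-i/C_\eps}$ for $i\ge1$. For non-squares $1\le i<D^2$ we have $|\Phi(i)|\le D^3e^{-D}|\Phi|_t$, by \eqref{dio}. For $i\ge D^2$ we have $|\Phi(i)|\lesssim i\|\Phi\|_0$. Removing the positive non-squares from the sum, we obtain for large $D$
$$\Bigl|\sum_{i\le0\text{ or }i\in\cS}T(i)F_i\Phi(i)\Bigr|\le\|p\|\kappa e^{2\eps D}|\Phi|_t .$$

We make three choices, each of which leaves a single term in this sum. For $-n\le j\le0$, take $T=S$, and let $p$ be $\zeta^j$ times the Taylor polynomial of $e^{-Dh}$ of degree $|j|$. For a square $j\le n$, take $T=S_j$ and $p=\zeta^j$. These two choices give
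\begin{equation}\label{up1}
|\Phi(j)|\le e^{-D/4}|\Phi|_t\qquad(|j|\le n,\ \ j\le0\text{ or }j\in\cS).
\end{equation}
For a square $j$ with $n/R<j\le n$, take $T=S_j$ and $p=\zeta^{j-i_0}$. By \eqref{big},
\begin{equation}\label{up2}
|\Phi(j)|\le2D\kappa e^{(2\eps-c_1)D}|\Phi|_t .
\end{equation}

\emph{Step 3: interpolation.}
Take $\chi\in C_c^\infty(J^\circ)$ with $0\le\chi\le1$ and $\Re\tilde h\le\eps-\ell$ wherever $\chi\ne1$. For $0\le i\le n$, let $p_i$ be the Taylor polynomial of $e^{-D\tilde h}$ of degree $i$. Let $\Psi_i$ correspond to $\gamma=\frac12\chi\zeta^{-i}p_ie^{D\tilde h}$. Since $\zeta^{-i}p_ie^{D\tilde h}=\zeta^{-i}+O(\zeta)$, Parseval's identity gives
$$\Bigl(\sum_{j\ge0}|\Psi_i(j)-\delta_{ij}|^2\Bigr)^{1/2}\le\|p_i\|e^{(\eps-\ell)D},\qquad[\Psi_i]\le2\|p_i\|\,\frac{e^{\eps D}}\kappa .$$
Here $[\Psi]^2=\|\Psi\|_0^2+e^{2D}\sum_{j>n}a_j|\Psi(j)|^2$.

The matrix $(\Psi_i(j))_{0\le i,j\le n}$ differs from the identity by entries of size at most $e^{-4\ell D/5}$. Inverting it, we get functions $\widetilde\Psi_i$ with $\widetilde\Psi_i(j)=\delta_{ij}$ for $0\le j\le n$, and
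\begin{equation}\label{int}
[\widetilde\Psi_i]\le e^{\ell D/5}/\kappa,\qquad[\widetilde\Psi_1]\le e^{2\eps D}/\kappa .
\end{equation}
For the second bound, use $\|p_1\|\le CD$ and $\widetilde\Psi_1=\Psi_1-\sum_{j\le n}(\Psi_1(j)-\delta_{1j})\widetilde\Psi_j$.

For any $\Phi$, the function $\Phi_0=\Phi-\sum_{1\le i\le n,\,i\notin\cS}\Phi(i)\widetilde\Psi_i$ belongs to $\cP_0$. It agrees with $\Phi$ at $0$ and at the squares up to $n$. By \eqref{dio} and \eqref{int},
\begin{equation}\label{corr}
|\Phi_0|_t\le\bigl(1+D^4e^{-4\ell D/5}\bigr)|\Phi|_t\le2|\Phi|_t .
\end{equation}

\emph{Step 4: the choice of $t$.}
Let $k_j(t)$ be the norm of evaluation at $j$ on $(\cP_0,|\cdot|_t)$. Put
$$\mathcal N=\cS\cap[1,n/R],\qquad\Theta(t)=t\sum_{j\in\mathcal N}a_jk_j(t)^2 .$$
The function $\Theta$ is continuous, and $\Theta(1)<1$ by \eqref{up1}. Testing with $\widetilde\Psi_1$ gives $\Theta(t)\ge ta_1\kappa^2e^{-4\eps D}$. So we can fix $t$ with
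$$\Theta(t)=1,\qquad1\le t\le a_1^{-1}\kappa^{-2}e^{4\eps D}.$$
Since $4\eps<2\ell$, we have $2R^2t\le e^{2D}$ for large $D$.

For $\Phi\in\cP_0$, the squares in $\mathcal N$ contribute at most $|\Phi|_t^2$ to the last sum in $\|\Phi\|_t^2$. By \eqref{up2}, those in $(n/R,n]$ contribute at most $4a_1^{-1}D^3e^{(8\eps-2c_1)D}|\Phi|_t^2\le|\Phi|_t^2$. Hence
\begin{equation}\label{low}
M(t)\ge k_0^2/3 .
\end{equation}

\emph{Step 5: division.}
Let $j\in\mathcal N$, and let $\Phi\in\cP_0$ vanish at $j$. Then $\Phi_1=\Phi/(\xi-j)$ belongs to $\cP_0$. In $|\Phi_1|_t^2$, the terms with index $|i|>n$ sum to at most $4n^{-2}|\Phi|_t^2$. The other terms sum to at most $2ne^{-D/2}|\Phi_1|_t^2$, by \eqref{up1}. So $|\Phi_1|_t\le3|\Phi|_t/n$, and
$$|\Phi(0)|=j|\Phi_1(0)|\le3R^{-1}k_0|\Phi|_t .$$
Now split a general $\Phi\in\cP_0$ orthogonally, along the kernel of evaluation at $j$ and its orthogonal line. This gives
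$$|\Phi(0)|\le k_0\frac{|\Phi(j)|}{k_j}+\frac{3k_0}R|\Phi|_t .$$
Square this, multiply by $ta_jk_j^2$, and sum over $\mathcal N$, using $\Theta(t)=1$. By \eqref{corr}, the result extends to every $\Phi\in\cP^{-1/4}$ in the form
$$|\Phi(0)|^2\le2k_0^2\Bigl(t\sum_{j\in\mathcal N}a_j|\Phi(j)|^2+\frac{36}{R^2}|\Phi|_t^2\Bigr)\le\frac{74k_0^2}{R^2}\,\|\Phi\|_{R^2t}^2 .$$
Together with \eqref{low}, this proves the lemma.
\end{proof}

\end{document}
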